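# The Fourier restriction problem for Mandelbrot cascades and Gaussian multiplicative chaos

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to its boundary, the full range of $L^p\to L^q$ Fourier extension estimates for Mandelbrot cascades and subcritical Gaussian multiplicative chaos, on cubes and on nondegenerate curves in every dimension. The answer is explicit in the multifractal spectrum. On curved hypersurfaces we obtain the sharp range for $p\le2$, and for all $p$ when the chaos is sufficiently intermittent. The method also gives the sharp $L^2$ restriction threshold for Brownian motion, and measures on sets of any dimension $\alpha\in(0,d)$ that attain the endpoint $q=2d/\alpha$.

## 1. Introduction

### 1.1. Previous results

Mandelbrot and Kahane asked for the harmonic analysis of multiplicative random measures $\mu$. Their Fourier dimension is now known in the main cases. It was found for cascades by Chen, Li and Suomala [CLS] and by Chen, Han, Qiu and Wang [CHQW]. Gaussian multiplicative chaos (GMC) was treated in [LQT, CLQ], and cascades on planar curves by Ryou and Suomala [RS].

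These results concern the single function $\widehat\mu$. The restriction problem asks for which $p,q$ one has $\|\widehat{f\mu}\|_{L^q(\mathbb R^d)}\le C\|f\|_{L^p(\mu)}$ for all $f$, including those chosen after seeing $\mu$.

Let $D_s$ be the $L^s$-dimension of $\mu$, and let $\alpha_{\min}=D_\infty$. For $p=2$, the Stein–Tomas theorem of Mockenhaupt, Mitsis and Bak–Seeger [Moc, Mi, BS] gives $q>2+4(d-\alpha_{\min})/\dim_F\mu$. It was applied to cascades in [CHQW]. The best general bound I know for cascades is that of Carnovale, Fraser and de Orellana [CFO]:
$$q>\inf_{s>1}\Big(\frac{2s}{s-1}+\frac{4(d-D_s)}{\dim_F\mu}\Big),$$
together with their refinement using the Fourier spectrum. These bounds are sharp in the extreme case $\dim_F\mu=2\alpha_{\min}$, but in general they leave a gap. For fractal percolation of dimension $\alpha\le2$ they give $q>4d/\alpha-2$, while the necessary condition is $q\ge2d/\alpha$.

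For monofractal random measures, convolution methods give sharp results at even integers $q$ [CS, SS2]. Łaba and Wang [LW] reached $q>2d/\alpha$ for specially built Cantor sets, using $\Lambda(q)$ sets and decoupling. Ryou [Ry] similarly reached $q>6/\alpha$ on the parabola.

### 1.2. Results

Let $X=[0,1)^k$, and let $\mathcal D_n$ be its dyadic cubes of side $2^{-n}$. The measure $\mu$ on $X$ is one of the following.

* **A cascade** generated by a variable $W\ge0$ with all moments finite, $\mathbb EW=1$ and $\mathbb E\,W\log_2W<k$. Put $\varphi(t)=k(t-1)-\log_2\mathbb EW^t$.
* **A GMC** with parameter $0<\gamma<\sqrt{2k}$, for a centred Gaussian field on a neighbourhood of $\overline X$ whose covariance is $-\log|x-y|$ plus a smooth function. Put $\varphi(t)=(t-1)(k-\gamma^2t/2)$.

The function $\varphi$ is concave, with $\varphi(1)=0$ and $0<\varphi'(1)\le k$. Hence $\varphi(t)/t$ increases strictly up to some $t_c\in(1,\infty]$ and is nonincreasing afterwards. For $1<r\le\infty$ put
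$$\kappa(r)=\sup_{1<t<r}\varphi(t)/t .$$
Then $D_r=r\kappa(r)/(r-1)$ and $\alpha_{\min}=\kappa(\infty)$.

Let $\Gamma$ be a smooth map from a neighbourhood of $\overline X$ to $\mathbb R^d$, of one of three kinds.

| Case | Assumption | $\Lambda$ |
|---|---|---|
| cube | $k=d$, $\Gamma(x)=x$ | $d$ |
| curve | $k=1<d$, $\det(\Gamma',\dots,\Gamma^{(d)})\ne0$ | $d(d+1)/2$ |
| hypersurface | $k=d-1$, an immersion with nonzero Gaussian curvature | $d+1$ |

Write $e(t)=e^{2\pi it}$ and $\mathcal Ef(\xi)=\int e(-\xi\cdot\Gamma(x))f(x)\,d\mu(x)$. We study the inequality
$$\|\mathcal Ef\|_{L^q(\mathbb R^d)}\le C\|f\|_{L^p(\mu)}\qquad\text{for all }f,\tag{1}$$
where $C<\infty$ may be random. Define
$$r(p,u)=\frac{u(p-1)}{p-u}\ \text{ if }p>u,\qquad r(p,u)=\infty\ \text{ if }p\le u,\qquad r(\infty,u)=u.$$

**Theorem 1.** *Almost surely on $\{\mu\neq0\}$, the following holds for all $1<p\le\infty$ and $2\le q<\infty$. Put $r=r(p,2)$, $\rho=r(p,q)$ and*
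$$T(p,q)=\max\Big\{\frac{d\,p'}{\kappa(r)},\ \frac{\Lambda\,p'}{\kappa(\rho)}\Big\}.$$

1. *In all three cases, (1) fails if $q<T(p,q)$.*
2. *For cubes and curves, (1) holds if $q>T(p,q)$.*
3. *For hypersurfaces, (1) holds if $q>(d+1)p'/\kappa(r)$. This threshold equals $T(p,q)$ whenever $r\ge t_c$. In particular it does so for $p\le2$, and for every $p$ if $t_c\le2$.*

Here are some special cases.

* On the cube, the threshold for $p\ge2$ is $2d/D_r$. It moves from $2d/\alpha_{\min}$ at $p=2$ to $2d/D_2$ at $p=\infty$. For fractal percolation it is $2d/\alpha$. This includes $\alpha>2$, where the measure is not Salem [CLS].
* For fractal percolation on the circle, the range is $\alpha q>\max\{4,3p'\}$. This is the Fefferman–Zygmund range with $q$ replaced by $\alpha q$.
* For the Liouville measure of the planar Gaussian free field, on a square compactly contained in the domain, the $L^2$ threshold is $8/(2-\gamma)^2$. For GMC on $S^2\subset\mathbb R^3$ with $1\le\gamma<2$, stereographic charts give the threshold $8p'/(2-\gamma)^2$ for every $p$.

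Theorem 1 does not decide the boundary $q=T(p,q)$. It also leaves open part of the hypersurface problem, which for $W\equiv1$ is Stein's restriction conjecture.

The method has two further consequences. Recall that an $L^2(\nu)\to L^q$ extension estimate forces $\nu(B(x,\delta))\le C\delta^{2d/q}$, and hence
$$\dim_H\operatorname{spt}\nu\ge2d/q.\tag{2}$$

**Theorem 2.** *For every $0<\alpha<d$ there is a probability measure $\nu$ on $\mathbb R^d$, whose support is compact and has Hausdorff and box dimension $\alpha$, such that $\|\widehat{f\nu}\|_{2d/\alpha}\le C\|f\|_{L^2(\nu)}$.*

This is the endpoint missing from [LW]. The case $d/\alpha\in\mathbb N$ is treated in [CS].

**Theorem 3.** *Let $0<\alpha\le\min\{d,2\}$. Let $\theta$ be a probability measure on $[0,1]$ with $\theta(I)\le C|I|^{\alpha/2}$ for all intervals $I$, and let $\nu$ be its image under Brownian motion in $\mathbb R^d$. Almost surely, $f\mapsto\widehat{f\nu}$ is bounded from $L^2(\nu)$ to $L^q$ for all $q>2d/\alpha$.*

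For the occupation measure in dimension $d\ge2$ this gives $q>d$, and the threshold is sharp by (2). The Stein–Tomas argument gives $q>2d-2$.

### 1.3. Method

Let $\mathcal E_0$ be the operator $\mathcal E$ with Lebesgue measure in place of $\mu$. The central result, Theorem 4.1, is a weighted and localized form of the following statement. If $\beta<\alpha_{\min}$, then for every unit vector $f\in L^2(\mu)$ and every $\delta\in(0,1)$ there is $F\in L^2(X)$ with
$$\|F\|_2\lesssim\delta^{(\beta-k)/2},\qquad \|\mathcal Ef-\mathcal E_0F\|_{L^\infty(\mathbb R^d)}\lesssim\delta^{\beta/2}.$$
We then estimate each level set of $\mathcal Ef$ with its own choice of $\delta$.

Several ideas are borrowed. Lemma 2.1 is Maurey's empirical method, used as in work on restricted isometries by Bourgain [Bo] and Haviv–Regev [HR]. Obtaining a dense model from the Hahn–Banach theorem follows Gowers [Go]. The martingale viewpoint is that of [SS1, CLS]. For curves we use the Bourgain–Guth decomposition [BGu]; compare [HL].

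**Notation.** Constants $C,c$ are deterministic from now on. Constants in $\lesssim$ may be random and may depend on the fixed exponents. They never depend on scales, cubes, frequencies or functions.

## 2. From a single set to all functions

Fix a ball $\Sigma\subset\mathbb R^d$. Constants in this section depend only on $\Sigma$ and $d$.

**Lemma 2.1.** *For each integer $L\ge2$ there are families $\mathcal A_1,\dots,\mathcal A_L$ of Borel subsets of $\Sigma$, with $\log|\mathcal A_l|\le C4^lL^2$, having the following property. If $\|g\|_1\le1$ and $g$ is supported in an axis-parallel cube of side $2^L$, then there are $A_l\in\mathcal A_l$ with*
$$\{x\in\Sigma:|\widehat g(x)|>2^{-l}\}\subset A_l\subset\{x\in\Sigma:|\widehat g(x)|>2^{-l-1}\}.$$

*Proof.* Translating $g$ does not change $|\widehat g|$, so we may take the cube to be $[0,2^L]^d$. Split the real and imaginary parts of $g$ into positive and negative parts. This gives $\widehat g(x)=\mathbb E[\zeta e(-\xi\cdot x)]$ for a random pair $(\zeta,\xi)$, with $\zeta\in\{0,\pm2,\pm2i\}$ and $\xi$ in the cube. Round $\xi$ to the lattice $c2^{-L}\mathbb Z^d$. For small $c$ this changes the expectation by at most $2^{-L-4}$ on $\Sigma$.

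Let $P$ be the average of $N=\lceil C4^lL\rceil$ independent copies of the rounded function $\zeta e(-\xi\cdot x)$. Take a $c4^{-L}$-net of $\Sigma$ with at most $C4^{Ld}$ points. By Hoeffding's inequality, with positive probability $|P-\mathbb EP|\le2^{-l-4}$ on this net. Both $P$ and $\mathbb EP$ are $C2^L$-Lipschitz. So some realization satisfies $|P-\widehat g|\le2^{-l-2}$ on all of $\Sigma$.

Take $A_l=\{x\in\Sigma:|P(x)|>3\cdot2^{-l-2}\}$. As $g$ varies, there are at most $(C4^{Ld})^N$ possible functions $P$. ∎

**Proposition 2.2.** *Let $\nu,\nu'$ be random finite measures on $\Sigma$, and let $m>0$. Suppose that for every Borel set $A$,*
$$\mathbb E\exp\big((\nu(A)-2\nu'(A))/m\big)\le1.\tag{3}$$
*Then, with probability at least $1-e^{-L^2}$, every $g\in L^1$ supported in an axis-parallel cube of side $2^L$ satisfies*
$$\int|\widehat g|^2d\nu\le48\int|\widehat g|^2d\nu'+\big(CmL^3+4^{-L}\nu(\Sigma)\big)\|g\|_1^2.$$

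*Proof.* By Markov's inequality and a union bound, with the stated probability we have
$$\nu(A)\le2\nu'(A)+C4^lL^2m\qquad(A\in\mathcal A_l,\ 1\le l\le L).$$
Suppose $\|g\|_1=1$, and put $\psi=\sum_l4^{-l}1_{A_l}$, with $A_l$ from Lemma 2.1. On $\Sigma$ we have $|\widehat g|^2\le4^{-L}+4\psi$ and $\psi\le6|\widehat g|^2$. The displayed bound gives $\int\psi\,d\nu\le2\int\psi\,d\nu'+CmL^3$. Combining these inequalities proves the claim. ∎

The next lemma removes the support condition.

**Lemma 2.3.** *Let $\nu,\sigma$ be finite measures and $b\ge0$. Suppose that*
$$\int|\widehat g|^2d\nu\le\int|\widehat g|^2d\sigma+b\|g\|_1^2$$
*whenever $g$ is supported in an axis-parallel cube of side $R$. Then this holds for all $g\in L^1$, with $b$ replaced by $b+\eta$, where*
$$\eta=\sup_\xi\ \min\{1,d|\xi|/R\}\,|\widehat\nu(\xi)-\widehat\sigma(\xi)|.$$

*Proof.* Put $\tau=\nu-\sigma$. Then
$$\int|\widehat g|^2d\tau=\iint g(\xi)\overline{g(\xi')}\,\widehat\tau(\xi-\xi')\,d\xi\,d\xi'.$$
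Take a uniformly shifted grid of cubes $U$ of side $R$. It separates $\xi$ from $\xi'$ with probability at most $\min\{1,d|\xi-\xi'|/R\}$. Hence the integral above differs by at most $\eta\|g\|_1^2$ from the average over shifts of $\sum_U\int|\widehat{g1_U}|^2d\tau$. Each such sum is at most $b\sum_U\|g1_U\|_1^2\le b\|g\|_1^2$. ∎

## 3. Preliminaries on the models

### 3.1. Standard facts

For GMC it suffices to treat one field. By [JSW, Theorem A], two log-correlated fields whose covariances differ by a smooth function can be coupled to differ by a continuous function near $\overline X$. Their chaos measures then differ by a continuous positive density, which does not affect the validity of (1).

Fix a smooth, radial, positive definite function $\Phi$, supported in the unit ball, with $\Phi(0)=1$. We use the field $\sum_{n\ge1}Y_n$, where the $Y_n$ are independent smooth Gaussian fields with covariances
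$$\int_{2^{n-1}}^{2^n}\Phi(u(x-y))\,\frac{du}u .$$
Put $W_n=\exp(\gamma Y_n-\frac{\gamma^2}2\log2)$. For cascades, let $W_n$ instead take independent values, distributed as $W$, on the cubes of $\mathcal D_n$.

In both cases $\mu$ is the limit of the measures with densities $\mu_n=W_1\cdots W_n$, and $\varphi(t)=k(t-1)-\log_2\mathbb EW_n(x)^t$. Let $\mathcal F_n=\sigma(W_1,\dots,W_n)$. For $Q\in\mathcal D_n$ put
$$M(Q)=|Q|\sup_Q\mu_n,\qquad M^*(Q)=M(Q)+\mu(Q).$$
We use the following facts.

**(F1)** $\mathcal D_n$ splits into at most $\chi=3^k$ classes, within each of which the restrictions $W_n|_Q$ are jointly independent.

**(F2)** For bounded Borel $h$, we have $\mathbb E[\mu(h)\mid\mathcal F_n]=\mu_n(h)$.

**(F3)** For $Q\in\mathcal D_n$ we have $\mu(Q)\le M(Q)Z_Q$, where $Z_Q$ is independent of $\mathcal F_n$ and distributed as $\mu(X)$. If $t>1$ and $\varphi(t)>0$, then $\mathbb EZ_Q^t<\infty$ and $\mathbb E\mu(Q)^t\le C2^{-n(k+\varphi(t))}$.

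**(F4)** Almost surely, uniformly in $Q\in\mathcal D_n$, we have $M(Q)\le2^{o(n)}\mu_n(Q)$ and $\|\mu_n\|_{C^1(Q)}\lesssim2^{Cn}$.

**(F5)** Almost surely on $\{\mu\ne0\}$, for all $1<r\le\infty$,
$$\liminf_{n\to\infty}-\tfrac1n\log_2\|(\mu(Q))_{Q\in\mathcal D_n}\|_{\ell^r}=\kappa(r).$$

For (F1), group the cubes by their indices modulo 3. Facts (F2) and (F3) are the classical nondegeneracy, scaling and moment theorems [KP, RV].

Fact (F4) is immediate for cascades. For GMC, each $Y_n$ is a rescaled copy of $Y_1$. Gaussian concentration and Borel–Cantelli therefore give $\sup_X|\nabla Y_n|\lesssim2^n\sqrt n$. Hence $|\nabla\log\mu_n|\lesssim2^n\sqrt n$, and (F4) follows since $\sup_n\mu_n(X)<\infty$.

Fact (F5) is the known $L^r$-spectrum. See [Mol, BGo] and the proof of [CLS, Lemma 2.2] for cascades, and [Be] for GMC. The case $r=\infty$ follows by letting $r\to\infty$. We use (F5) only for necessity.

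### 3.2. Two lemmas

For cascades, a version of the first lemma appears in [RS].

**Lemma 3.1.** *Let $1<r\le\rho\le\infty$ and $\varepsilon>0$. For $J\in\mathcal D_j$ and $n\ge j$, let $S_n(J)$ be the $\ell^r$ norm of $(M^*(Q):Q\in\mathcal D_n,\ Q\subset J)$. Almost surely, for all $0\le j\le n$,*
$$\|(S_n(J))_{J\in\mathcal D_j}\|_{\ell^\rho}\lesssim2^{\varepsilon n-j\kappa(\rho)-(n-j)\kappa(r)}.$$

*Proof.* Choose $1<a<b<t_c$, with $a\le r$ and $b\le\rho$, such that $\varphi(a)/a>\kappa(r)-\varepsilon/3$ and $\varphi(b)/b>\kappa(\rho)-\varepsilon/3$. Put $u=b/a$.

Let $\widetilde\mu$ be the model built from the weights $W_n^a/\mathbb EW_n^a$. Its structure function satisfies $\widetilde\varphi(u)=\varphi(b)-u\varphi(a)>0$. Thus it is nondegenerate, and (F3) applies to it with exponent $u$. By Jensen's inequality, $\sum_{Q\subset J}\mu_n(Q)^a\le2^{-n\varphi(a)}\widetilde\mu_n(J)$.

Minkowski's inequality conditional on $\mathcal F_n$, followed by (F2) and (F3), gives
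$$\mathbb E\sum_{J\in\mathcal D_j}\Big(\sum_{Q\subset J}\mu_n(Q)^a(1+Z_Q)^a\Big)^u\le C2^{-nu\varphi(a)}\sum_J\mathbb E\widetilde\mu_n(J)^u\le C2^{-j\varphi(b)-(n-j)u\varphi(a)}.$$
Apply Markov's inequality, with a loss of $2^{\varepsilon nb/3}$, and Borel–Cantelli over the pairs $(j,n)$. The lemma follows from $M^*(Q)\le2^{o(n)}\mu_n(Q)(1+Z_Q)$ and the monotonicity of $\ell^s$ norms. ∎

We also need some polynomial Fourier decay. Its exponent is irrelevant.

**Lemma 3.2.** *There is $c>0$ such that, almost surely, $|\mathcal E1_Q(\xi)|\lesssim(1+|\xi|)^{-c}$ for all dyadic cubes $Q$ and all $\xi$.*

*Proof.* The map $\Gamma$ is of finite type. Van der Corput's estimate [St, Ch. VIII], applied after smoothing $1_Q$, gives $c_0>0$ such that
$$|\mathcal E_01_Q(\xi)|\le C(1+|\xi|)^{-c_0}\quad\text{uniformly in }Q.\tag{4}$$
By (F2), and (F3) with $t\in(1,2]$ close to 1, there is $c_1>0$ with
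$$\mathbb E\|(\mu_n(Q))\|_{\ell^2(\mathcal D_n)}\le\mathbb E\|(\mu(Q))\|_{\ell^2(\mathcal D_n)}\le C2^{-c_1n}.\tag{5}$$

Let $\mathcal H$ be a finite family of functions bounded by 1. Condition on $\mathcal F_{i-1}$ and symmetrize within each class of (F1). The maximal inequality for Rademacher sums and (5) give
$$\mathbb E\max_{h\in\mathcal H}|\mu_i(h)-\mu_{i-1}(h)|\le C\sqrt{\log(2|\mathcal H|)}\,2^{-c_1i}.$$

Given a large integer $l$, put $n=\lfloor\epsilon l\rfloor$, where $\epsilon>0$ is small. Let $\mathcal H$ consist of the functions $1_Qe(-\xi\cdot\Gamma)$, where $Q$ has generation at most $n$, $\xi\in2^{-l}\mathbb Z^d$ and $2^{l-1}\le|\xi|\le2^{l+2}$. Then $\log|\mathcal H|\le Cl$. Summing over $i>n$ and using Borel–Cantelli gives
$$\max_{h\in\mathcal H}|\mu(h)-\mu_n(h)|\lesssim2^{-c_1n/2}.$$

To bound $\mu_n(h)$, replace $\mu_n$ by a constant on each cube of generation $N=\lfloor c_0l/(k+1)\rfloor\ge n$. By (F4) and (4),
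$$|\mu_n(h)|\lesssim2^{Cn}(2^{-N}+2^{Nk-c_0l}).$$
This decays exponentially in $l$ if $\epsilon$ is small.

The functions $\mathcal E1_Q$ are uniformly Lipschitz, so the bound extends to all $2^l\le|\xi|\le2^{l+1}$. Finally, cubes of generation greater than $n$ have mass $\lesssim2^{-c_1n/2}$, by (5) and Borel–Cantelli. ∎

## 4. The dense model theorem

Fix $0<\beta<\varphi'(1)$. Let $Q_n(x)$ be the cube of $\mathcal D_n$ containing $x$. For $J\in\mathcal D_j$ define
$$w_J(x)=2^{-4kj}+\sup_{n\ge j}2^{n\beta}M(Q_n(x)),\qquad \|f\|_J^2=\int_J|f|^2w_J\,d\mu .$$

**Theorem 4.1.** *Almost surely there is $C_\omega<\infty$ such that, with $\lambda_n=C_\omega(n+1)^22^{-n\beta/2}$, the following hold for all $0\le j\le n$ and $J\in\mathcal D_j$.*

*(a) For every $g\in L^1(\mathbb R^d)$,*
$$\Big(\int_J|\widehat g\circ\Gamma|^2\,\frac{d\mu}{w_J}\Big)^{1/2}\le\lambda_n\Big(2^{nk/2}\|\widehat g\circ\Gamma\|_{L^2(J,dx)}+\|g\|_1\Big).$$

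*(b) For every $f$ supported in $J$ with $\|f\|_J\le1$, there is $F\in L^2(J,dx)$ with*
$$\|F\|_2\le2^{nk/2}\lambda_n,\qquad\|\mathcal Ef-\mathcal E_0F\|_\infty\le\lambda_n.$$
*Moreover, $\|\mathcal Ef\|_\infty\le2\lambda_j$.*

*Proof.* Fix $n$, $J$, and a power of two $K\in[2^{-4kn},2^{kn}]$. Put $m_i=K2^{-i\beta}$, so that $m_n\ge2^{-5kn}$. For $N\ge j$ let
$$G_N=\{x\in J:M(Q_i(x))\le m_i\text{ for }j\le i\le N\},\qquad G=\bigcap_NG_N.$$
Put $\nu_N=\mu_N|_{G_N}$ and $\nu=\mu|_G$.

**Step 1: an exponential moment.** Let $A$ be a Borel set and $N>n$. Given $\mathcal F_{N-1}$, the variable $\nu_N(A\cap Q)$, for $Q\in\mathcal D_N$, depends only on $W_N|_Q$. It lies in $[0,m_N]$ and has mean at most $\nu_{N-1}(A\cap Q)$.

Use Hölder's inequality across the classes of (F1), independence within them, and $e^y\le1+y+y^2$ on $[0,1]$. For $s\ge0$ with $\chi sm_N\le1$, we obtain
$$\mathbb E[e^{s\nu_N(A)}\mid\mathcal F_{N-1}]\le\exp\big((s+\chi s^2m_N)\,\nu_{N-1}(A)\big).$$
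Let $m=4\chi\sum_{i>n}m_i\le Cm_n$. Set $s_N=1/m$ and $s_{i-1}=s_i+\chi s_i^2m_i$ for $n<i\le N$. By induction all these numbers are at most $2/m$, so $\chi s_im_i\le1$ for $i>n$. Iterating the inequality gives
$$\mathbb E\exp\big((\nu_N(A)-2\nu_n(A))/m\big)\le1.$$

The set $G_N$ is an $\mathcal F_N$-measurable union of cubes of $\mathcal D_N$. So (F2) gives $\mathbb E[\nu(A)\mid\mathcal F_N]\le\nu_N(A)$. By martingale convergence, $\nu(A)\le\liminf_N\nu_N(A)$ almost surely. Fatou's lemma now proves (3) for the pair $\Gamma_*\nu$, $\Gamma_*\nu_n$.

**Step 2: the local inequality.** Apply Proposition 2.2 with $\Sigma\supset\Gamma(\overline X)$ and $L=L_0(n+1)$, where $L_0$ is a large deterministic integer. For each $n$ there are $2^{O(n)}$ pairs $(J,K)$, so Borel–Cantelli applies. Also $\nu_n\le m_n2^{nk}\,dx|_J$. Hence, almost surely, for all large $n$ and all $J,K$,
$$\int_G|\widehat g\circ\Gamma|^2d\mu\le48\,m_n2^{nk}\int_J|\widehat g\circ\Gamma|^2dx+Cn^3m_n\|g\|_1^2\tag{6}$$
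whenever $g$ is supported in an axis-parallel cube of side $2^L$.

**Step 3: removing the support condition.** Since $\beta<\varphi'(1)$, we can choose $t>1$ with $c_2:=\varphi(t)-\beta(t-1)>0$. By Lemma 3.1, for $N\ge n$,
$$\mu(G_N\setminus G)\le\sum_{i>N}\sum_{Q\in\mathcal D_i}\mu(Q)\Big(\frac{M(Q)}{m_i}\Big)^{t-1}\lesssim K^{1-t}2^{-c_2N/2}.$$
The set $G_N$ consists of at most $2^{Nk}$ cubes. Lemma 3.2 therefore gives
$$|\mathcal E1_G(\xi)|\lesssim2^{Nk}(1+|\xi|)^{-c}+K^{1-t}2^{-c_2N/2}.$$
Take $N=n+\lfloor\frac c{2k}\log_2(1+|\xi|)\rfloor$. Then
$$|\mathcal E1_G(\xi)|\lesssim2^{C_3n}(1+|\xi|)^{-c_3},$$
where $C_3$ and $c_3\in(0,1]$ are deterministic and independent of $L_0$. By (4), a bound of the same form holds for the Fourier transform of $48m_n2^{nk}\Gamma_*(dx|_J)$.

The error in Lemma 2.3 is therefore $\eta\lesssim2^{C_3n-c_3L}$. If $L_0$ is large enough, then $\eta\le2^{-5kn}\le m_n$ for all large $n$. So (6) holds for all $g\in L^1$.

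**Step 4: summing over $K$.** Write $G=G(K)$. Since $\{w_J\le K\}\subset G(K)$ and $w_J\ge2^{-4kn}$, we have on $J$
$$w_J^{-1}\le2^{-kn}+\sum_K2K^{-1}1_{G(K)}.$$
There are $O(n)$ values of $K$, and $\beta<k$. Summing (6) proves (a) for all large $n$. For the finitely many remaining $n$, enlarge $C_\omega$ and use $|\widehat g|\le\|g\|_1$.

**Step 5: duality.** By Fubini, Cauchy–Schwarz and (a),
$$\Big|\int g\,\mathcal Ef\Big|\le\lambda_n\big(2^{nk/2}\|\widehat g\circ\Gamma\|_{L^2(J)}+\|g\|_1\big).$$
By Hahn–Banach, the functional $(\widehat g\circ\Gamma,g)\mapsto\int g\,\mathcal Ef$ extends to $L^2(J)\oplus L^1(\mathbb R^d)$ with the same bound. Thus there are $F$ and $H$, with $\|F\|_2\le2^{nk/2}\lambda_n$ and $\|H\|_\infty\le\lambda_n$, such that
$$\int g\,\mathcal Ef=\int_J(\widehat g\circ\Gamma)F\,dx+\int gH\qquad(g\in L^1).$$
This says that $\mathcal Ef=\mathcal E_0F+H$. For the last assertion, take $n=j$ and use $\|\mathcal E_0F\|_\infty\le|J|^{1/2}\|F\|_2$. ∎

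## 5. Proof of Theorem 1

For the positive assertions it suffices to treat a fixed pair $(p,q)$. Indeed, (1) persists when $p$ or $q$ increases, and the thresholds are continuous, so a countable dense set of pairs is enough.

We may also assume $p\ge2$. For $p\le2$ the conditions read $q/p'>\Lambda/\kappa(\infty)$. That case follows from $p=2$ by interpolation with the trivial $L^1\to L^\infty$ bound.

### 5.1. Removing the weight

For $p\ge2$ we have $r-1=p/(p-2)$ and $r/(r-1)=2/p'$, with the usual limiting interpretations. Fix
$$0<\beta<2\kappa(r)/p',$$
as close to the upper limit as needed. Concavity gives $\kappa(r)\le\varphi'(1)(1-1/r)$. Hence $\beta<\varphi'(1)$, and Theorem 4.1 applies.

We claim that for every $\varepsilon>0$, almost surely,
$$\Big(\sum_{J\in\mathcal D_j}\|f\|_J^q\Big)^{1/q}\lesssim2^{j(\beta/2-\kappa(\rho)/p'+\varepsilon)}\|f\|_{L^p(\mu)}.\tag{7}$$

By Hölder's inequality, $\|f\|_J\le H_J\|f1_J\|_{L^p(\mu)}$, where $H_J^2=\|w_J\|_{L^{r-1}(J,\mu)}$. Bound the supremum in $w_J$ by a sum, and note that $\|M(Q_n(\cdot))\|_{L^{r-1}(J,\mu)}\le S_n(J)^{2/p'}$. This gives
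$$H_J\lesssim2^{-2kj}+\sum_{n\ge j}2^{n\beta/2}S_n(J)^{1/p'}.$$
Since $q\ge2$, we have $\rho\ge r$. Apply Lemma 3.1, sum the geometric series, and use $\kappa(\rho)\le k$ for the first term. We get
$$\|(H_J)_{J\in\mathcal D_j}\|_{\ell^{\rho p'}}\lesssim2^{j(\beta/2-\kappa(\rho)/p'+\varepsilon)}.$$
Finally, $1/(\rho p')=(1/q-1/p)_+$, so Hölder's inequality in $J$ proves (7).

### 5.2. Cubes and hypersurfaces

We have $\|\mathcal E_0F\|_{q_0}\le C\|F\|_2$ with $q_0=2\Lambda/k$. For cubes this is Plancherel's theorem. For hypersurfaces it is the Stein–Tomas theorem [St, Ch. IX].

Let $\|f\|_X\le1$, and take $F$ from Theorem 4.1(b) at generation $n$. Then
$$|\{|\mathcal Ef|>2\lambda_n\}|\le|\{|\mathcal E_0F|>\lambda_n\}|\le C\lambda_n^{-q_0}\|F\|_2^{q_0}\le C2^{n\Lambda}.$$
Wherever $\mathcal Ef\ne0$, we have $2\lambda_{n+1}<|\mathcal Ef|\le2\lambda_n$ for some $n\ge0$. Therefore
$$\|\mathcal Ef\|_q^q\le C\sum_{n\ge0}\lambda_n^q2^{n\Lambda}.\tag{8}$$
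The series converges if $q\beta>2\Lambda$. We can choose such a $\beta$ whenever $q>\Lambda p'/\kappa(r)$. Together with (7) for $j=0$, this proves the positive assertions for cubes and hypersurfaces.

### 5.3. Curves

Suppose $q>T(p,q)$, and choose $\beta$ with $q\beta>2d$. Write $f_J=f1_J$.

**A multilinear estimate.** Taking divided differences shows that there is $\ell_0>0$ such that
$$|\det(\Gamma'(t_1),\dots,\Gamma'(t_d))|\ge c\prod_{a<b}|t_a-t_b|$$
whenever the $t_a$ lie in an interval of length $\ell_0$. Let $J_1,\dots,J_d\in\mathcal D_j$ lie in such an interval and be *separated*, meaning that their mutual distances are at least $2^{-j}$.

The map $(t_a)\mapsto\sum_a\Gamma(t_a)$ is injective on $\prod_aJ_a$. Indeed, $\sum_a(\Gamma(t_a)-\Gamma(s_a))=\sum_a(t_a-s_a)v_a$, where $v_a$ is the average of $\Gamma'$ between $s_a$ and $t_a$. The determinant of the $v_a$ is an average of nonzero determinants of one sign, so the $v_a$ are linearly independent.

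A change of variables and Plancherel's theorem now give, for $F_a\in L^2(J_a)$,
$$\Big\|\prod_a\mathcal E_0F_a\Big\|_2^2\le C2^{jd(d-1)/2}\prod_a\|F_a\|_2^2.$$
Suppose $\max_a\|f\|_{J_a}\le1$. Apply Theorem 4.1(b) to each $f_{J_a}$, at a generation $n\ge j$. Then
$$\big|\{\min_a|\mathcal Ef_{J_a}|>2\lambda_n\}\big|\le\lambda_n^{-2d}\Big\|\prod_a\mathcal E_0F_a\Big\|_2^2\le C2^{jd(d-1)/2+nd}.$$
Also $|\mathcal Ef_{J_a}|\le2\lambda_j$. Sum over $n\ge j$ as in (8), using $q\beta>2d$. By homogeneity, for every $f$,
$$\big\|\min_a|\mathcal Ef_{J_a}|\big\|_q\lesssim\lambda_j2^{j\Lambda/q}\max_a\|f\|_{J_a}.\tag{9}$$

**The linear estimate.** Fix a small $\varepsilon>0$, and an integer $h$ with $2^{-h}\le\ell_0$ and $4d\le2^{\varepsilon h}$. For $I\in\mathcal D_{lh}$, call its subintervals in $\mathcal D_{(l+1)h}$ its children. Let $B_I$ be the maximum of $\min_a|\mathcal Ef_{J_a}|$ over separated $d$-tuples of children. Then, pointwise,
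$$|\mathcal Ef_I|\le2^{h+1}B_I+4d\max_{J\text{ child of }I}|\mathcal Ef_J|.\tag{10}$$
To see this, call a child significant at $\xi$ if $|\mathcal Ef_J(\xi)|\ge2^{-h-1}|\mathcal Ef_I(\xi)|$. If at least $2d-1$ children are significant, then $d$ of them are separated, and the first term suffices. Otherwise the second term suffices, because the other children contribute at most $|\mathcal Ef_I(\xi)|/2$.

Iterate (10), starting from $\mathcal D_h$. The remainder at generation $lh$ is at most
$$C(4d)^l\max_{J\in\mathcal D_{lh}}\mu(J)^{1/p'}\|f\|_{L^p(\mu)}.$$
By Lemma 3.1 this tends to zero if $\varepsilon$ is small. Hence
$$|\mathcal Ef|\le C\sum_{l\ge1}2^{\varepsilon lh}\max_{I\in\mathcal D_{lh}}B_I.$$
Bound each maximum by an $\ell^q$ sum, and apply (9) and then (7):
$$\|\mathcal Ef\|_q\lesssim\sum_j2^{\varepsilon j}\lambda_j2^{j\Lambda/q}\Big(\sum_{J\in\mathcal D_j}\|f\|_J^q\Big)^{1/q}\lesssim\sum_j(j+1)^22^{j(\Lambda/q-\kappa(\rho)/p'+2\varepsilon)}\|f\|_{L^p(\mu)}.$$
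Since $q>\Lambda p'/\kappa(\rho)$, the series converges for small $\varepsilon$.

### 5.4. Necessity

Suppose that (1) holds, and let $Q\in\mathcal D_n$. We have $|\mathcal E1_Q|\ge\mu(Q)/2$ on the ball $|\xi|\le c2^n$. By Taylor's formula the same bound holds on a box, depending on $Q$, of volume at least $c2^{n\Lambda}$. For curves this box is
$$\{\xi:|\xi\cdot\Gamma^{(a)}(t_Q)|\le c2^{na},\ 1\le a\le d\},\qquad t_Q\in Q.$$
For hypersurfaces it has tangential sides $c2^n$ and normal side $c2^{2n}$.

Apply (1) to $f=\sum_Q\pm b_Q\mu(Q)^{-1/p}1_Q$, where the sum is over cubes of positive mass and the signs are independent. Then $\|f\|_{L^p(\mu)}=\|b\|_{\ell^p}$. Since $q\ge2$,
$$\mathbb E\Big|\sum\pm z_Q\Big|^q\ge\Big(\sum|z_Q|^2\Big)^{q/2}\ge\sum|z_Q|^q.$$
Use the first lower bound on the common ball, and the second on the boxes. This gives
$$2^{nd/q}\|(b_Q\mu(Q)^{1/p'})\|_{\ell^2}+2^{n\Lambda/q}\|(b_Q\mu(Q)^{1/p'})\|_{\ell^q}\lesssim\|b\|_{\ell^p}.$$
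A diagonal operator from $\ell^p$ to $\ell^u$ has norm equal to the $\ell^s$ norm of its entries, where $1/s=(1/u-1/p)_+$. Therefore
$$2^{nd/q}\|(\mu(Q))\|_{\ell^r(\mathcal D_n)}^{1/p'}+2^{n\Lambda/q}\|(\mu(Q))\|_{\ell^\rho(\mathcal D_n)}^{1/p'}\lesssim1.$$
By (F5), $q\ge T(p,q)$. This completes the proof of Theorem 1. ∎

## 6. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** Work in the cube case. Since $\alpha<d$, we can choose $p_n\in(0,1]$ with
$$m_n:=\frac{2^{-nd}}{p_1\cdots p_n}\asymp(n+1)^{-5}2^{-n\alpha}.$$
On each cube of $\mathcal D_n$, independently, let $W_n$ equal $1/p_n$ with probability $p_n$, and $0$ otherwise. Then $M(Q)\in\{0,m_n\}$ for $Q\in\mathcal D_n$.

For Borel $A$, we have $\mathbb E(\mu_i(A)-\mu_{i-1}(A))^2\le m_i|A|$. So these martingales are bounded in $L^2$. Consequently (F2) holds, $\mu\ne0$ with positive probability, and $\mathbb E\sum_{Q\in\mathcal D_n}\mu(Q)^2\le Cm_n$. This gives (5). Facts (F1) and (F4) are immediate, so the proof of Lemma 3.2 applies.

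Steps 1 and 2 of Theorem 4.1 now apply with these $m_n$ and with $G_N=G=J=X$, since $\sum_{i>n}m_i\le Cm_n$. Lemmas 3.2 and 2.3 extend (6) to all $g\in L^1$. Step 5 then gives the conclusion of Theorem 4.1(b), with weight 1 and
$$\lambda_n\asymp\big((n+1)^3m_n\big)^{1/2}\asymp(n+1)^{-1}2^{-n\alpha/2}.$$
For $q=2d/\alpha$, the series (8) is comparable to $\sum(n+1)^{-q}<\infty$. This proves the extension estimate.

The support of $\mu$ is covered by $\mu_n(X)/m_n\lesssim(n+1)^52^{n\alpha}$ closed cubes of side $2^{-n}$. Its upper box dimension is thus at most $\alpha$. On $\{\mu\ne0\}$ its Hausdorff dimension is at least $\alpha$, by (2). Normalize such a realization. ∎

**Proof of Theorem 3.** Let $B$ be the Brownian motion. Fix a ball $\Sigma$ and restrict all measures to it. It suffices to prove the conclusion on the event $B([0,1])\subset\Sigma$. Let $\delta=2^{-n}$, with $n\ge1$.

First we bound the mass of balls. For a ball $U$ of radius $\delta$, the conditional expectation of $\theta\{t>s:B_t\in U\}$, given the path up to time $s$, is at most
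$$C\int\min\{1,\delta^d|t-s|^{-d/2}\}\,d\theta(t)\le Cn\delta^\alpha.$$
Ordering the times gives $\mathbb E\nu(U)^l\le l!\,(Cn\delta^\alpha)^l$ for all $l$, so $\nu(U)/(n\delta^\alpha)$ has an exponential tail. A union bound over a cover of $\Sigma$ and Borel–Cantelli give, almost surely,
$$\sup_U\nu(U)\lesssim n^2\delta^\alpha.\tag{11}$$

Next we verify (3). Let $I_i=[i\delta^2,(i+1)\delta^2)$ and $\nu_i=B_*(\theta|_{I_i})$. Each $\nu_i$ has mass at most $m=C\delta^\alpha$. For $i\ge1$, let $\nu_i'$ be its conditional expectation given the path up to time $(i-1)\delta^2$.

Since $e^y\le1+2y$ on $[0,1]$, the corresponding conditional expectation of $\exp((\nu_i(A)-2\nu_i'(A))/m)$ is at most 1. Multiply over even $i$ and over odd $i$ separately, and apply Cauchy–Schwarz. This proves (3) for $\sum_{i\ge1}\nu_i$ and $\nu'=\sum_{i\ge1}\nu_i'$, with $2m$ in place of $m$.

The density of $\nu'$ at $x$ is at most
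$$\delta^{-d}\sum_{i\ge1}\theta(I_i)\exp\big(-|x-B_{(i-1)\delta^2}|^2/4\delta^2\big).$$
Terms with $|x-B_{(i-1)\delta^2}|>n\delta$ contribute $O(1)$ in total. For the other terms, Lévy's modulus of continuity places $B(I_i)$ within distance $2n\delta$ of $x$, when $n$ is large. By (11), the density is therefore $\lesssim n^{d+2}\delta^{\alpha-d}$.

Apply Proposition 2.2 with $L=L_0n$, and bound the contribution of $\nu_0$ by $m\|g\|_1^2$. Almost surely, for all $n$,
$$\int|\widehat g|^2d\nu\lesssim n^{d+2}2^{-n\alpha}\Big(2^{nd}\int_\Sigma|\widehat g|^2dx+\|g\|_1^2\Big)$$
for $g$ supported in axis-parallel cubes of side $2^L$.

By Kahane's theorem [Ka, Ch. 17], $\widehat\nu$ almost surely decays like a fixed negative power of $|\xi|$. So does $\widehat{1_\Sigma}$. For large $L_0$, Lemma 2.3 therefore removes the support condition. The duality argument of Step 5 and the level-set argument (8) now apply with $\lambda_n\asymp(n+1)^{(d+2)/2}2^{-n\alpha/2}$ and $\Lambda=d$. The series converges for all $q>2d/\alpha$. ∎
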